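\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\eps{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title[Switching in Time-Optimal Control]{Switching in Time-Optimal Control:\\ Stable Chattering and Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Time-optimal trajectories of a system $\dot q=f(q)+ug(q)$, $|u|\le 1$, have corners. How many can they have? We answer two questions of Agrachev. In every dimension $n\ge 4$ we find an open set of pairs $(f,g)$, each of which has a time-optimal trajectory with infinitely many corners. So no genericity assumption removes optimal chattering in these dimensions. We also construct a polynomial pair on $\R^{12}$ and two points such that every time-optimal trajectory joining them switches on a set of times of positive measure. So a Cantor set of switchings cannot be avoided in the analytic category. The methods are a calibration, ``magnetic'' coordinates, and the periods of excursions from a singular line.
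\end{abstract}

\maketitle

\section{Introduction: Motivation, results, credits}

To move a cart from rest to rest in the least time, push as hard as you can and then brake as hard as you can. The optimal control switches once. In an example found by Fuller \cite{Fuller}, on the other hand, the optimal control switches infinitely often in a finite time. This is called chattering. Both examples can be written as time-optimal problems for a system
\begin{equation}\label{system}
\dot q=f(q)+u\,g(q),\qquad |u|\le 1,
\end{equation}
on a manifold of dimension $n$. Is chattering an accident of Fuller's equations? Can anything worse happen?

Agrachev put these questions first in his list of open problems \cite[Problem I]{Agrachev}, in the following form.

\smallskip
{\sc Question A.} If the pair $(f,g)$ is generic, are the time-optimal trajectories piecewise smooth?

{\sc Question B.} Suppose that $f$ and $g$ are real analytic and that two points are joined by a time-optimal trajectory. Are they joined by one with at most countably many switchings?
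\smallskip

The answer to Question A is yes for $n=2$, and there are partial positive results for $n=3$; see \cite{Agrachev,AS}. Kupka \cite{Kupka} and Zelikin and Borisov \cite{ZB} showed that in high dimensions chattering \emph{extremals} of the maximum principle survive perturbation. It was not known whether these extremals are optimal \cite{Agrachev}. The optimal chattering arcs of \cite{ZB} are attached to singular arcs of order two, which generic pairs do not have \cite{BK}. In the other direction, Boarotto and Sigalotti \cite{BS} proved that for generic pairs the set of switchings is at most countable.

For Question B, Sussmann \cite{Sussmann} proved that the trajectory can be chosen with a nowhere dense set of switchings. This leaves room for a Cantor set. The Cantor sets found in \cite{ZLH}, for two inputs, are sets of extremals rather than sets of switching times. The recently discovered nonsmooth subRiemannian minimizers \cite{CJM,RSS,CLN} have finitely many singular times.

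Theorem \ref{thm1} answers Question A in the negative for every $n\ge4$. Theorem \ref{thm2} answers Question B in the negative, with a switching set of nearly full measure. As far as we know both questions were open. Question A for $n=3$ is not settled here.

The proofs share some features and vocabulary with the method by which Bravo-Doddoli and Montgomery \cite{BM} found globally minimizing geodesics in jet space. They collapse the vertical coordinates to a single magnetic coordinate $z=\int F(x)\,dy$, and calibrate by a function affine in $y$ and $z$. They then eliminate the remaining competitors by studying their periods,  that is, the changes of the coordinates along an excursion, and their costs, the differences between time and period. For Theorem \ref{thm1} we single out one coordinate whose lag behind time serves as the cost, and we calibrate by a function affine in the state (sections \ref{sec:setup1}--\ref{sec:proof1}). For Theorem \ref{thm2} a magnetic coordinate confines all competitors to an algebraic set. Inside it the periods of the jet coordinates count excursions, and so can test whether the time is a rational number (sections \ref{sec:setup2} and \ref{sec:proof2}).

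\subsection{Credits}
The degenerate points at which our chattering starts are of Kupka's type, and the existence of chattering extremals there is in substance due to \cite{Kupka,ZB}. We reprove it because we need an estimate. The sign pattern used for this is classical in oscillation theory \cite{KC}. The weighted coordinates are privileged coordinates in the sense of \cite{Bellaiche}. That simple zeros of a switching function give quadratic growth of the cost is a standard tool for finitely many switchings; see \cite{Felgenhauer}. Confining a curve by the integral of a square goes back to \cite{Montgomery,LS}. Recovering an atomic measure from its moments is Prony's method.

\section{Set-up. Theorems. Miscellany.}

\subsection{Set-up}
Let $f,g$ be smooth vector fields on a manifold $X$. A \emph{trajectory} is a solution of (\ref{system}) with a measurable control $u$. It is \emph{time-optimal} if no trajectory joins its endpoints in less time. A \emph{switching time} is a time near which the trajectory is not smooth. We give pairs $(f,g)$ the topology of $C^\infty$ convergence on compact sets. Sets open in this topology are also open in the Whitney topology, so a nonempty open set meets every generic set of pairs.

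\subsection{Main results}

\begin{theorem}\label{thm1}
On every manifold of dimension $n\ge4$ there is a nonempty open set of pairs $(f,g)$ with the following property. System (\ref{system}) has a trajectory $\bar q:[0,T]\to X$ whose control takes the values $\pm1$ and changes sign exactly at a sequence of times $t_1>t_2>\cdots\to0$. It is the only trajectory that joins its endpoints in time at most $T$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $0<\kappa<1/6$. There are polynomial vector fields $f,g$ on $\R^{12}$ and two points, joined by at least one trajectory, with the following properties. Every trajectory joining them has duration $1$, and so is time-optimal. None of these trajectories is $C^1$ near any time $t\in(0,1)$ that satisfies
\begin{equation}\label{dioph}
|t-N/M|>\kappa/|M|^{3}\quad\text{for all integers } N \text{ and } M\ne0 .
\end{equation}
In particular each of them has a set of switching times of measure at least $1-6\kappa$.
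\end{theorem}

The last sentence follows from the others, since the times that violate (\ref{dioph}) have measure at most $\sum_{M\ge1}2\kappa(M+1)/M^3<6\kappa$.

Thus for $n\geq 4$ ``countable'' cannot be replaced by ``finite'' in the theorem of Boarotto and Sigalotti. In Sussmann's theorem ``nowhere dense'' cannot be replaced by ``countable'', or even by ``of measure zero''.

\subsection{Miscellany}

\subsubsection{Dimensions} The starting point of $\bar q$ is found by solving four equations, which is why we need $n\ge4$. We made no attempt to lower the dimension $12$.

\subsubsection{Carnot groups} The fields built for Theorem \ref{thm2} are triangular. So there is a number $k$ such that the endpoint of a solution of $\dot q=u_1f+u_2g$ depends only on its starting point and on the iterated integrals of $(u_1,u_2)$ of order at most $k$. These integrals are coordinates on the free Carnot group of rank $2$ and step $k$.

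\begin{corollary}
Give this group the subFinsler norm $\max(|u_1|,|u_2|)$. It contains two points at distance $1$ such that every unit speed minimizing geodesic between them has a set of nonsmooth times of positive measure.
\end{corollary}

\begin{proof}
Take the endpoints of the curve with controls $(1,u)$, where $u$ is the control of a trajectory in Theorem \ref{thm2}. Every curve joining them has $\int u_1=1$. So they are at distance $1$, and a unit speed minimizer has $u_1\equiv1$. Its control $u_2$ then steers (\ref{system}) between the two points of Theorem \ref{thm2}. It cannot be continuous near a time satisfying (\ref{dioph}).
\end{proof}

\section{Setting up for theorem \ref{thm1}}\label{sec:setup1}

\subsection{The normal form}
Use coordinates $q=(s,x,y,z)$ on $\R^n$, with $z\in\R^{n-3}$. Give them the weights
\[
w_s=w_x=1,\qquad w_y=2,\qquad w_z=3,
\]
and write $w(\alpha)$ for the weight of a multi-index $\alpha$. An index $z$ stands for each of $z_1,\dots,z_{n-3}$. Put
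\[
f_0=(1-\tfrac12y^2)\,\partial_s+x\,\partial_y+y\,\partial_{z_1}.
\]
The trajectories of $(f_0,\partial_x)$ from the origin satisfy $\ddot y=u$ and $t-s=\frac12\int y^2$. So the lag of $s$ behind time is Fuller's cost.

\begin{definition}
Let $k_s=4$, $k_x=0$, $k_y=1$, $k_z=2$. A pair is in \emph{$\eta$-normal form} if $g=\partial_x$ and $f=f_0+r$, where the Taylor series at $0$ of each component $r_j$ has no monomial of weight less than $k_j$, and its monomials of weight $k_j$ have coefficients of modulus at most $\eta$.
\end{definition}

In this section and the next, $(f,g)$ is in $\eta$-normal form and $\eta$ is small, depending only on $n$. The constants $C,c>0$ and those in $O(\cdot)$ depend only on $n$. Define boxes of points and of covectors by
\begin{align*}
Q_t&=\{q:\ |s|\le2t,\ |x|\le2t,\ |y|\le2t^2,\ |z|\le t^3\},\\
P_t&=\{p:\ |p_s-1|\le t,\ |p_x|\le t^4,\ |p_y|\le t^3,\ |p_z|\le\sqrt\eta\,t^2\}.
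\end{align*}
There is a time $T_0\in(0,\eta]$, depending on $f$, such that $Q_{T_0}$ lies in the interior of the chart and
\begin{equation}\label{symbol}
|\partial^\alpha r_j|\le C\eta\,t^{k_j-w(\alpha)}\quad\text{on }Q_t,\qquad |\alpha|\le2,\quad 0<t\le T_0 .
\end{equation}
To see this, expand $r_j$ to order six. The monomials of weight $k_j$ satisfy (\ref{symbol}). Those of greater weight gain a factor of $t$. The remainder and its first two derivatives are bounded on $Q_t$ by a multiple of $t^5$.

\subsection{Extremal equations}
Since $g$ is constant, the adjoint equation is $\dot p=-p\cdot Df(q)$, and the switching function is $p_x$. Set
\[
\phi_0=p_x,\qquad\phi_1=-p_y,\qquad\phi_2=-y,\qquad\phi_3=-x .
\]

\begin{lemma}\label{boxes}
Take any control, and let $0<\tau\le t\le T_0$.

a) If $q(\tau)\in Q_\tau$ then $q(t)\in Q_t$. If $q(0)=0$ then $q(t)\in Q_t$.

b) If $(q,p)(\tau)\in Q_\tau\times P_\tau$ then $p(t)\in P_t$, and
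\begin{equation}\label{chain}
\dot\phi_i=\phi_{i+1}+O(\sqrt\eta\,t^{3-i})\quad(i=0,1,2),\qquad \dot\phi_3=-u+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
On $Q_t$, estimate (\ref{symbol}) gives $|\dot s|<2$, $|\dot x|<2$, $|\dot y|<4t$ and $|\dot z|<3t^2$. So $q$ cannot leave the growing box. The origin lies in every $Q_\tau$ and the system is autonomous. Hence $q(0)=0$ gives $q(t)\in Q_{t+\tau}$, and we let $\tau\to0$.

On $P_t$ we have $|p_j|\le2t^{4-k_j}$, so $p\cdot\partial_ir=O(\eta t^{4-w_i})$. The adjoint equation becomes
\begin{gather*}
\dot p_s=O(\eta t^3),\qquad \dot p_x=-p_y+O(\eta t^3),\qquad \dot p_z=O(\eta t),\\
\dot p_y=p_s\,y-p_{z_1}+O(\eta t^2)=y+O(\sqrt\eta\,t^2).
\end{gather*}
Thus $|\dot p_s|<1$, $|\dot p_x|<4t^3$, $|\dot p_y|<3t^2$ and $|\dot p_z|<2\sqrt\eta\,t$, so $p$ cannot leave $P_t$. These equations, with $\dot y=x+r_y$ and $\dot x=u+r_x$, give (\ref{chain}).
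\end{proof}

\subsection{A chattering extremal}
Let $\mathcal B=[\frac1{200},1]\times[\frac1{20},1]\times[\frac13,1]$. Say that $(q,p)\in Q_\tau\times P_\tau$ is \emph{ready at time $\tau$ with sign $\sigma=\pm1$} if
\[
\phi_0=0\quad\text{and}\quad \sigma\,(\phi_1/\tau^3,\ \phi_2/\tau^2,\ \phi_3/\tau)\in\mathcal B .
\]

\begin{lemma}\label{arc}
Suppose that $(q,p)$ is ready at time $\tau\le T_0/9$ with sign $\sigma$, and apply the control $u=\sigma$. Then the solution is ready with sign $-\sigma$ at some time $\tau'\in[2\tau,9\tau]$, and
\[
\sigma\phi_0(t)\ge c\,\tau^3\min(t-\tau,\ \tau'-t)\quad\text{on }[\tau,\tau'].
\]
\end{lemma}

\begin{proof}
Put $\psi_i(h)=\sigma\tau^{i-4}\phi_i(\tau+\tau h)$ for $0\le h\le8$, and $b_i=\psi_i(0)$. Let
\[
\Psi(h)=b_1h+\tfrac12b_2h^2+\tfrac16b_3h^3-\tfrac1{24}h^4 .
\]
By (\ref{chain}), $\psi_i=\Psi^{(i)}+O(\sqrt\eta)$ for $0\le i\le3$, and $\psi_0'=\Psi'+O(\sqrt\eta)$.

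By Descartes' rule $\Psi$ has exactly one positive zero $\ell$, which is simple. It satisfies $\ell^3=24b_1+12b_2\ell+4b_3\ell^2$, so $4/3<\ell<7$. Write
\[
b_1=\lambda_1\ell^3/24,\qquad b_2=\lambda_2\ell^2/12,\qquad b_3=\lambda_3\ell/4 .
\]
The $\lambda_i$ are positive and have sum $1$. Therefore
\begin{align*}
-\Psi'(\ell)&=\ell^3\big(\tfrac16-\tfrac{\lambda_1}{24}-\tfrac{\lambda_2}{12}-\tfrac{\lambda_3}8\big)\in\ell^3\,[\tfrac1{24},\tfrac18],\\
-\Psi''(\ell)&=\ell^2\big(\tfrac12-\tfrac{\lambda_2}{12}-\tfrac{\lambda_3}4\big)\in\ell^2\,[\tfrac14,\tfrac12],\\
-\Psi'''(\ell)&=\ell\big(1-\tfrac{\lambda_3}4\big)\in\ell\,[\tfrac34,1].
\end{align*}
Since $\frac47<\frac{\ell}{1+\ell}<\frac78$, the triple $\big(-\Psi^{(i)}(\ell)/(1+\ell)^{4-i}\big)_{i=1,2,3}$ lies in
\[
[\tfrac1{130},\tfrac18]\times[\tfrac4{49},\tfrac12]\times[\tfrac37,\tfrac78],
\]
a compact subset of the interior of $\mathcal B$.

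The polynomials $\Psi$ form a compact family, with simple zeros at $0$ and $\ell$, and $\psi_0(0)=0$. So for small $\eta$ the first positive zero $\tilde\ell$ of $\psi_0$ is $\ell+O(\sqrt\eta)$, and $\psi_0(h)\ge c\min(h,\tilde\ell-h)$ on $[0,\tilde\ell]$. The corresponding triple for the $\psi_i$ at $\tilde\ell$ still lies in $\mathcal B$. Take $\tau'=\tau(1+\tilde\ell)$.
\end{proof}

\begin{proposition}\label{extremal}
There are times $T_0\ge T=t_0>t_1>\cdots$ with $2\le t_j/t_{j+1}\le9$, a control $\bar u$ equal to $+1$ and $-1$ alternately on the intervals $(t_{j+1},t_j)$, and a solution $(\bar q,p)(t)\in Q_t\times P_t$ with $\bar q(0)=0$, such that
\begin{equation}\label{transversal}
\bar u(t)\,p_x(t)\ge c\,t^3\operatorname{dist}(t,\{t_j\})\quad\text{on }(0,T).
\end{equation}
\end{proposition}

\begin{proof}
The point $q=(0,-\tau/2,-\tau^2/2,0)$, $p=(1,0,-\tau^3/2,0)$ is ready at time $\tau$ with sign $+1$. Apply Lemma \ref{arc} repeatedly, until a switching time exceeds $T_0/9$. Number the switching times backwards from this last one. As $\tau\to0$ their number tends to infinity. Along a subsequence each switching time converges, the sign on the last arc is fixed, and the solutions converge locally uniformly. All the stated bounds pass to the limit. Finally, $\bar q(t)\in Q_t$ gives $\bar q(0)=0$.
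\end{proof}

\section{Calibrations: the extremal is optimal}\label{sec:cal}

We calibrate $\bar q$ by the function
\[
S(t,q)=p(t)\cdot(q-\bar q(t)).
\]
Let $q:[0,T']\to X$ be any trajectory from the origin, with control $u$ and with $T'\le T$. By Lemma \ref{boxes} it stays in the chart and $q(t)\in Q_t$. Write $\delta=q-\bar q$ and $v=u-\bar u$, and set
\[
W=t|\delta_s|+t|\delta_x|+|\delta_y|+|\delta_z|/t,\qquad
D=\int_0^{T'}\big(\delta_y^2+|p_x|\,|v|\big)\,dt .
\]
Note that $W=O(t^2)$. Norms are taken in $L^2(0,T')$.

The next lemma is the main point. The perturbation $r$ can destroy the convexity of Fuller's cost, but the two terms of $D$ together control every component of $\delta$.

\begin{lemma}\label{coercive}
$\|W\|^2\le CD$.
\end{lemma}

\begin{proof}
The box $Q_t$ is convex, so (\ref{symbol}) gives $r_j(q)-r_j(\bar q)=O(\eta t^{k_j-2}W)$. Hence
\begin{gather*}
\dot\delta_s=O(t^2W),\qquad |\dot\delta_z|\le|\delta_y|+C\eta W,\\
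\dot\delta_x=v+O(\eta W/t^2),\qquad \dot\delta_y=\delta_x+O(\eta W/t).
\end{gather*}
Hardy's inequality $\|t^{-1}\int_0^th\|\le2\|h\|$ and $T\le\eta$ turn the first line into
\begin{equation}\label{hardy}
\|t\delta_s\|+\|\delta_z/t\|\le C\|\delta_y\|+C\eta\|W\| .
\end{equation}

To bound $\delta_x$, fix $I=[\tau/2,\tau]$ with $\tau\le T'$, and let $m=\int_I|v|$. The oscillation of $\delta_x$ on $I$ is at most $m+C\eta\tau^{-2}\int_IW$. Take a bump function $\chi\ge0$ supported in $I$, with integral $1$, $\chi\le C/\tau$ and $|\chi'|\le C/\tau^2$. Integrate the equation for $\dot\delta_y$ against $\chi$, by parts. This gives $|\int\chi\delta_x|\le C\tau^{-2}\int_I(|\delta_y|+\eta W)$. The two estimates bound $\sup_I|\delta_x|$, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{local}
\int_It^2\delta_x^2\le C\tau^3m^2+C\int_I(\delta_y^2+\eta^2W^2).
\end{equation}

The switching time nearest to a point of $I$ lies in $[\tau/18,9\tau]$, and there are at most eight of these. So the points of $I$ within distance $m/64$ of $\{t_j\}$ have measure at most $m/4$. Since $|v|\le2$, they carry at most half of $\int_I|v|$. On the rest of $I$ we have $|p_x|\ge c\tau^3m$ by (\ref{transversal}). Thus
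\[
\tau^3m^2\le C\int_I|p_x|\,|v| .
\]
Insert this in (\ref{local}), sum over $\tau=2^{-i}T'$, and use (\ref{hardy}). We get $\|W\|^2\le CD+C\eta^2\|W\|^2$, and the last term can be absorbed.
\end{proof}

\begin{proposition}\label{optimal}
There is an $\eta_0\in(0,\frac12)$, depending only on $n$, such that for every pair in $\eta_0$-normal form, $\bar q$ is the only trajectory that joins its endpoints in time at most $T$.
\end{proposition}

\begin{proof}
Since $\bar u=\operatorname{sign}p_x$ and $|u|\le1$, we have $p_xv=-|p_x||v|$. By the adjoint equation,
\[
\frac d{dt}S(t,q(t))=-|p_x||v|-\tfrac12p_s\delta_y^2+p\cdot\big(r(q)-r(\bar q)-Dr(\bar q)\delta\big).
\]
By (\ref{symbol}) and $|p_j|\le2t^{4-k_j}$, the last term is $O(\eta W^2)$. Also $p_s\ge\frac12$. Integrating and using Lemma \ref{coercive}, we find for small $\eta$ that
\[
S(T',q(T'))\le-\tfrac14D+C\eta D\le-\tfrac18D .
\]
Suppose now that $q(T')=\bar q(T)$. We have $p(T')=ds+O(\eta)$, while $\dot{\bar q}$ is bounded and has $s$-component $1+O(\eta)$. Therefore
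\[
S(T',q(T'))=\int_{T'}^Tp(T')\cdot\dot{\bar q}(t)\,dt\ge\tfrac12(T-T').
\]
So $T'=T$ and $D=0$. Since $p_x\ne0$ almost everywhere, $u=\bar u$.
\end{proof}

\section{Proof of theorem \ref{thm1}}\label{sec:proof1}

It remains to find an open set of pairs each of which can be put in $\eta_0$-normal form at some point.

\subsection{The model}
Let $\eps=\eta_0/2$, so that $0<\eps<\frac14$, and put
\[
g_*=\partial_x,\qquad f_*=f_0-U\,\partial_s,\qquad U=\eps s^2x^2+yx^3+z_1x^2 .
\]
This pair is in $\eps$-normal form. Place it on a coordinate ball in $X$ and extend it arbitrarily. Let $(f,g)$ be close to $(f_*,g_*)$. Flowing along $g$ from the hyperplane $x=0$ gives coordinates, close to the old ones on a smaller ball, in which $g=\partial_x$.

\subsection{Adapting the coordinates at a point}
Translate the coordinates so that they are centered at a point $q_0$ near $0$. We change $y$, $z$ and $s$ in turn. The new coordinates do not involve $x$, so $g$ remains $\partial_x$.

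{\sc Step 1.} Replace $y$ by $y-\alpha s$, with $\alpha$ chosen so that the derivative $fy$ vanishes at $q_0$.

{\sc Step 2.} Subtract from each $z_i$ a combination of $s$, $s^2$ and $y$, chosen so that $fz_i$, $f^2z_i$ and $gfz_i$ vanish at $q_0$. This is a linear system. For the model at $q_0=0$ its matrix is $\operatorname{diag}(1,2,1)$ and its solution is zero. So it is uniquely solvable.

Now $f(q_0)$ and $g(q_0)$ span the $(s,x)$-plane. Hence $fy$ has no monomial of weight less than $1$, and $fz_i$ has none of weight less than $2$.

{\sc Step 3.} Let $\mathcal S$ be the span of
\[
s,\ s^2,\ s^3,\ s^4,\ y,\ sy,\ s^2y,\ y^2,\ z_1,\ sz_1,\ sz_i\ (i\ge2).
\]
Look for $\tilde s\in\mathcal S$ and $\theta\in\R^4$ such that, modulo terms of weight at least $4$,
\begin{equation}\label{theta}
f\tilde s-1=\theta_1x^2+\theta_2x^3+\theta_3sx^2+\theta_4z_1 .
\end{equation}
For the model at $q_0=0$, and modulo such terms, $f$ sends the listed monomials to
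\begin{equation}\label{images}
1,\ 2s,\ 3s^2,\ 4s^3,\ x,\ y+sx,\ 2sy+s^2x,\ 2xy,\ y,\ z_1+sy,\ z_i\ (i\ge2).
\end{equation}
Together with $x^2,x^3,sx^2,z_1$, these form a basis of the polynomials of weight at most $3$. So (\ref{theta}) is an invertible linear system, whose solution for the model at $0$ is $\tilde s=s$, $\theta=0$.

All three steps depend smoothly on $q_0$ and, together with their $q_0$-derivatives, continuously on $(f,g)$. For the model at $0$ they change nothing. Suppose that $\theta=0$, and use $\tilde s$ in place of $s$. This does not lower the weight of any monomial. So all the Taylor coefficients that must vanish in the normal form do vanish, and the others that matter are close to those of the model. The pair is therefore in $\eta_0$-normal form at $q_0$.

\subsection{Choosing the point}
Let $q_0$ have coordinates $s_0,x_0,y_0$ and $z_1=z_0$, the others being zero. We compute $\theta$ for the model to first order in $q_0$. To this order, Steps 1 and 2 write the original coordinates $s,x,y,z_1$ in terms of the new ones as
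\[
s_0+s,\qquad x_0+x,\qquad y_0+x_0s+y,\qquad z_0+y_0s+\tfrac12x_0s^2+z_1 .
\]
Substitute these in $f_*s=1-\frac12y^2-U$. Modulo terms of weight at least $4$, the first order variation is
\[
-y_0\,y-x_0\,sy-2\eps s_0\,sx^2-2\eps x_0\,s^2x-y_0\,x^3-z_0\,x^2-y_0\,sx^2 .
\]
By (\ref{theta}), the variation of $\theta$ is found by reducing this modulo the span of (\ref{images}). There $y\equiv0$, $sy\equiv-z_1$ and $s^2x\equiv2z_1$. So
\[
\theta=\big(-z_0,\ -y_0,\ -2\eps s_0-y_0,\ (1-4\eps)x_0\big)+O(|q_0|^2).
\]
The linear part is invertible. By the inverse function theorem, for every pair close enough to the model, $\theta$ has a zero $q_0$ close to $0$. Propositions \ref{extremal} and \ref{optimal} apply there, and Theorem \ref{thm1} follows. \qed

\section{Setting up for theorem \ref{thm2}}\label{sec:setup2}

The notation of sections \ref{sec:setup1}--\ref{sec:proof1} is not used again.

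\subsection{The intermediate space and its periods}
Let $\gamma(\xi)=(\xi,\xi^2,\dots,\xi^8)$. On $\R^{10}$, with coordinates $t$, $x$ and $m\in\R^8$, consider
\begin{equation}\label{base}
\dot t=1,\qquad\dot x=u,\qquad\dot m=x\,\gamma'(x^2).
\end{equation}
The coordinate $t$ is a clock, and we identify it with time. Up to constant factors the $m_i$ are among the jet coordinates $\int x^j\,dy$ of \cite{BM}, with $y=t$. Call $\{x=0,\ m=0\}$ the \emph{base line}. For $\sigma=\pm$ put $A^\sigma=m-\frac\sigma2\gamma(x^2)$. Then
\begin{equation}\label{A}
\dot A^\sigma=(1-\sigma u)\,x\,\gamma'(x^2),\qquad A^--A^+=\gamma(x^2).
\end{equation}
So $A^\sigma$ is constant while $u=\sigma$.

A positive or negative \emph{tent} of height $H$ is an arc on which $x$ goes at unit speed from $0$ to $H$, or to $-H$, and back. Its periods are
\[
\Delta t=2H,\qquad\Delta m=\pm\gamma(H^2).
\]
On its first half one of $A^\pm$ equals the initial value of $m$. On its second half the other equals the final value.

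\subsection{Counters and a marker}
We will use the following facts about Vandermonde matrices. All points are distinct and nonzero, and may be complex.
\begin{itemize}
\item[(V)] The vectors $\gamma(\xi)$ at up to eight points are independent. Their last six components at up to six points are independent. The vectors $\gamma(\xi),\gamma'(\xi)$ at up to four points are independent.
\end{itemize}
For $\xi\ne0$ and $\mu\in\{1,2\}$ write
\[
[\xi;N,M,\mu]=N\gamma(\xi)+M\gamma(4\xi)+\mu\gamma(9\xi).
\]
This is the moment vector of the measure $\nu=N\delta_\xi+M\delta_{4\xi}+\mu\delta_{9\xi}$. If $\xi=h^2$, then $N$ and $M$ count signed tents of heights $h$ and $2h$. The atom at $9\xi$ is the \emph{marker}. It identifies $\xi$, because $81\notin\{1,4,16\}$ gives
\begin{equation}\label{marker}
9\xi\in\{\xi',4\xi',9\xi'\}\ \text{ and }\ 9\xi'\in\{\xi,4\xi,9\xi\}\quad\Longrightarrow\quad\xi=\xi' .
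\end{equation}
Let $a=\kappa/18$ and $\Pi=\{A\in\R^8:A_3=\dots=A_8=0\}$. With all parameters real and $\xi\ne0$, define
\begin{align*}
\Gamma_\mu&=\Pi\cup\{[\xi;N,M,\mu]\},\qquad\mu=1,2,\\
\Gamma^*&=(\Pi\times\R)\cup\{([\xi;N,M,2],\tau):\ N=M\tau,\ M^8\xi=a^2\}.
\end{align*}

\begin{lemma}\label{algebraic}
a) The vector $[\xi;N,M,\mu]$ is not in $\Pi$, and it determines $\xi,N,M,\mu$.

b) The sets $\Gamma_1,\Gamma_2,\Gamma^*$ are real algebraic.

c) The set $\Gamma_\mu\setminus\Pi$ is an embedded submanifold with coordinates $(\xi,N,M)$.
\end{lemma}

The proof is in Appendix \ref{appendix}. The next lemma says where one can switch.

\begin{lemma}\label{switch}
Let $A=[\xi;N,M,\mu]$ and $A'\in\Gamma_{\mu'}$, and suppose that $A'-A$ is $0$ or $\pm\gamma(x^2)$.

a) If $(N,M)\notin\Z^2$, then $A'=[\xi;N',M',\mu']$ with $(N',M')\equiv(N,M)$ mod $\Z^2$.

b) If $\mu=2$, $\mu'=1$ and $A'=A-\gamma(x^2)$, then $x^2=9\xi$ and $A'=[\xi;N,M,1]$.
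\end{lemma}

\begin{proof}
If $A'=A$, use Lemma \ref{algebraic}(a). Otherwise $x\ne0$, and $A'$ is the moment vector of $\nu'=\nu\pm\delta_{x^2}$, which has at most four atoms. In both cases $\nu'\ne0$: in (a) it has a non-integer atom, and in (b) it has mass at least $1$ at $9\xi$. By (V), $A'\notin\Pi$. So $A'=[\xi';N',M',\mu']$ and, by (V) again,
\[
\nu'=N'\delta_{\xi'}+M'\delta_{4\xi'}+\mu'\delta_{9\xi'} .
\]

a) A non-integer atom of $\nu$ is one of $\nu'$, so $\xi'\in\{\xi,4\xi,\xi/4\}$. In the last two cases neither marker is an atom of the other measure. Then $\nu'-\nu$ has two atoms, which is false. So $\xi'=\xi$, and the claim follows.

b) Here $\nu'=\nu-\delta_{x^2}$. So $\nu'$ has positive mass at $9\xi$, and $\nu$ has positive mass at $9\xi'$. By (\ref{marker}), $\xi'=\xi$. Now compare the masses at $9\xi$.
\end{proof}

\subsection{The counters are integers}

\begin{lemma}\label{rigid}
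Fix $\sigma$, $\mu$ and a trajectory of (\ref{base}). Then $\dot A^\sigma=0$ at almost every time at which $A^\sigma=[\xi;N,M,\mu]$ with $(N,M)\ne(0,0)$.
\end{lemma}

\begin{proof}
At almost every such time $\dot A^\sigma$ is tangent to $\Gamma_\mu\setminus\Pi$. If $x=0$ it vanishes by (\ref{A}). Otherwise, for some numbers $c_i$,
\[
(1-\sigma u)\,x\,\gamma'(x^2)=c_1\gamma(\xi)+c_2\gamma(4\xi)+c_3\big(N\gamma'(\xi)+4M\gamma'(4\xi)+9\mu\gamma'(9\xi)\big).
\]
The bracket involves $\gamma'$ at two or more points, and the left side at only one. By (V), $c_3=0$, and then both sides vanish.
\end{proof}

Say that the branch $(\sigma,\mu)$ is \emph{active} at a given time if $A^\sigma\in\Gamma_\mu$ then.

\begin{proposition}\label{integer}
Suppose that a trajectory of (\ref{base}) on $[0,1]$ starts on the base line, and that at every time some branch is active. If $A^\sigma=[\xi;N,M,\mu]$ at some time, then $N$ and $M$ are integers.
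\end{proposition}

\begin{proof}
Suppose not, and fix this $\xi$ and the nonzero class of $(N,M)$ in $\R^2/\Z^2$. Let $\mathcal T$ be the set of times at which some active branch has this $\xi$ and this class. It is nonempty and closed. It does not contain $0$, where $A^\pm=0\in\Pi$. We reach a contradiction by showing that it is open in $[0,1]$.

Let $t_*\in\mathcal T$. By Lemma \ref{switch}(a), every branch active at $t_*$ lies outside $\Pi$ and has the same $\xi$ and the same class. The sets $\Gamma_\mu$ are closed, so only these branches can be active on a small closed interval $J$ around $t_*$. By continuity they stay outside $\Pi$ and their classes stay nonzero. By Lemma \ref{switch}(a) again, all the branches active at a time in $J$ give the same value of
\[
\Theta=(\xi,\ N\bmod1,\ M\bmod1).
\]
The times in $J$ at which a given branch is active form a closed set, and these finitely many sets cover $J$. On each of them $\Theta$ agrees with a Lipschitz function, by Lemma \ref{algebraic}(c). The derivative of that function vanishes almost everywhere on the set, by Lemma \ref{rigid}. So each component of $\Theta$ is continuous on $J$ and has an image of measure zero. Hence $\Theta$ is constant, and $J\subset\mathcal T$.
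\end{proof}

\section{Proof of theorem \ref{thm2}}\label{sec:proof2}

\subsection{Outline}
One magnetic coordinate confines the trajectory to an algebraic set $V$. A second pays a reward for time spent outside a subset $V_0$. The trajectory can leave $V_0$ only briefly, and only around a rational time $N/M$. The preparation for this takes so little time that all rationals together leave most of $[0,1]$ unused. A trajectory that collects the greatest possible reward must therefore crowd infinitely many of these events around each unused time.

\subsection{The system and its endpoints}
Define real algebraic subsets of $\R^{10}$ by
\[
V_0=\{A^+\in\Gamma_1\}\cup\{A^-\in\Gamma_1\},\qquad V=V_0\cup\{(A^-,\,t+x)\in\Gamma^*\}.
\]
The base line lies in $V_0$, and at each point of $V$ some branch is active. Choose nonnegative polynomials $F$ and $G$ in $(t,x,m)$ with zero sets $V$ and $V_0$. Add to (\ref{base}) the equations
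\[
\dot z=F,\qquad\dot w=G .
\]
This is a polynomial system (\ref{system}) on $\R^{12}$, with $g=\partial_x$.

Consider the controls on $[0,1]$ that steer the origin to a point with $x=0$, $m=0$ and $z=0$. One of them is $u\equiv0$. They form a weak-$*$ compact set, on which $w(1)$ is continuous. Let $w_*$ be its maximum. Our two points are the origin and
\[
(t,x,m,z,w)=(1,0,0,0,w_*).
\]
Every trajectory joining them has duration $1$ and stays in $V$. It maximizes $\int_0^1G\,dt$ among the trajectories of (\ref{base}) in $V$ that start and end on the base line. Fix one, and let $E\subset(0,1)$ be the open set of times at which it is outside $V_0$.

\subsection{Notches}
Take integers $N,M$ with $M\ne0$ and $|N|\le|M|$. Put $\tau=N/M$ and $h=a/M^4$. The \emph{notch} with these data is the arc
\[
x=\tau-t,\qquad A^-=[h^2;N,M,2],\qquad |t-\tau|\le3h .
\]
It is a trajectory with $u=-1$, and it lies in $V$. At both ends $A^+=[h^2;N,M,1]$. By Lemmas \ref{algebraic}(a) and \ref{switch}(b), its other points are outside $V_0$. So it earns a positive reward.

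\begin{lemma}\label{notches}
On the closure of each component of $E$ the trajectory is a notch.
\end{lemma}

\begin{proof}
On $E$ we have $A^-=[\xi;N,M,2]$ with $N=M(t+x)$ and $M^8\xi=a^2$. In particular $M\ne0$. By Lemma \ref{rigid}, $A^-$ is constant on each component. By Proposition \ref{integer}, $N$ and $M$ are integers. So $x=\tau-t$ and $\xi=h^2$, with $\tau$ and $h$ as above.

At the two ends of the component the trajectory is in $V_0$. Since $A^-\notin\Gamma_1$, we have $A^+\in\Gamma_1$ there, and Lemma \ref{switch}(b) gives $x^2=9h^2$. So the component is $(\tau-3h,\tau+3h)$. It lies in $(0,1)$, so $|N|\le|M|$.
\end{proof}

\begin{lemma}\label{excursion}
Every notch extends to a trajectory on $|t-\tau|\le\kappa/|M|^3$ which starts and ends on the base line and lies in $V_0$ outside the notch.
\end{lemma}

\begin{proof}
A tent lies in $V_0$ whenever its initial and final values of $m$ lie in $\Gamma_1$. Starting on the base line, make one positive tent of height $3h$. Then make $|N|$ tents of height $h$ and $|M|$ tents of height $2h$, with the signs of $N$ and $M$. This brings $m$ to $[h^2;N,M,1]$ through points of $\Gamma_1$, in time at most $12|M|h$.

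Apply $u=1$ for time $3h$, traverse the notch, and apply $u=1$ for time $3h$ again. On the two arcs with $u=1$ we have $A^+=[h^2;N,M,1]$. Finally, undo the tents in the reverse order by tents of the opposite signs. All this takes place within time $6h+12|M|h\le\kappa/|M|^3$ of $\tau$. Rest on the base line for the remaining time.
\end{proof}

\subsection{End of the proof}
Let $t_*\in(0,1)$ satisfy (\ref{dioph}), and suppose that our trajectory is $C^1$ near $t_*$.

First, $t_*$ is not in the closure of $E$. By (\ref{dioph}) it lies in no notch. If infinitely many notches accumulated at $t_*$, their centers $\tau_j\ne t_*$ would tend to $t_*$, with $x(\tau_j)=0$ and $\dot x(\tau_j)=-1$. The first condition gives $\dot x(t_*)=0$ and the second gives $\dot x(t_*)=-1$, a contradiction.

Let $(\alpha,\beta)$ be the component of $(0,1)\setminus\overline E$ that contains $t_*$. The trajectory earns no reward on this interval. There are two possibilities at $\alpha$.
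\begin{itemize}
\item The time $\alpha$ is the right end of a notch. Following the extension in Lemma \ref{excursion}, we reach the base line by the time $\tau+\kappa/|M|^3$. This is earlier than $t_*$, by (\ref{dioph}).
\item Either $\alpha=0$, or $\alpha$ is a limit of infinitely many notches. In the latter case their lengths tend to zero, so $|M|\to\infty$. At their centers $x=0$ and $m=O(|M|h^2)\to0$. Either way the trajectory is on the base line at time $\alpha$.
\end{itemize}
The same alternatives hold at $\beta$, with time reversed. So we can replace the trajectory on $(\alpha,\beta)$ by one that has the same endpoints in $\R^{10}$, stays in $V_0$, and rests on the base line during an open interval $J$ containing $t_*$.

Choose integers $N$ and $M$, with $M$ large, such that the interval $|t-N/M|\le\kappa/M^3$ lies in $J$. Insert there the trajectory of Lemma \ref{excursion}. The result stays in $V$, starts and ends on the base line, and earns more than $w_*$. This contradiction proves Theorem \ref{thm2}. \qed

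\appendix

\section{The algebraic sets}\label{appendix}

We prove Lemma \ref{algebraic}.

a) The measure $\nu$ is nonzero and has at most three atoms, so by (V) its moment vector is not in $\Pi$. If two such vectors agree, then so do the measures, by (V) again. Each marker is then an atom of the other measure, so (\ref{marker}) gives $\xi=\xi'$. The masses then agree as well. This argument also applies to complex $\xi,N,M$.

b) Let $Y_\mu\subset\C\times\C^8$ be defined by
\[
A_{i+2}-5\xi A_{i+1}+4\xi^2A_i=40\,\mu\,9^i\,\xi^{i+2},\qquad i=1,\dots,6 .
\]
For $\xi\ne0$ the solutions of this recurrence are exactly the vectors $[\xi;N,M,\mu]$ with $N,M\in\C$. For $\xi=0$ they form the complexification of $\Pi$. The equation with $i=1$ is a cubic in $\xi$ with constant leading coefficient. So the projection $Y_\mu\to\C^8$ is a finite map, and its image is algebraic. If a real point of the image is not in $\Pi$, then its parameters are real, by (a) and complex conjugation. So $\Gamma_\mu$ is the set of real points of the image, and is real algebraic.

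For $\Gamma^*$, note that
\[
A_1=\xi(N+4M+9\mu),\qquad A_2=\xi^2(N+16M+81\mu).
\]
Thus $\xi^2N$ and $\xi^2M$ are polynomials in $(\xi,A)$. Multiply $N-M\tau$ and $M^8\xi-a^2$ by a high power of $\xi$. They become polynomials in $(\xi,A,\tau)$ that vanish when $\xi=0$. Their common zeros in $Y_2\times\C$ project to an algebraic set, whose real points form $\Gamma^*$.

c) The cubic equation shows that $\xi$ is locally bounded as a function of $A\in\Gamma_\mu$, where we set $\xi=0$ on $\Pi$. Its graph is closed, so it is continuous. Hence $N$ and $M$ are continuous outside $\Pi$. The map $(\xi,N,M)\mapsto[\xi;N,M,\mu]$ is therefore a homeomorphism onto $\Gamma_\mu\setminus\Pi$. It is an immersion by (V), since $\mu\ne0$. \qed

\end{document}
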